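\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\A}{\mathbb A}\newcommand{\Q}{\mathbb Q}\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}\newcommand{\bs}{\backslash}
\newcommand{\GL}{\mathrm{GL}}\newcommand{\GSp}{\mathrm{GSp}}\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\OO}{\mathrm O}\newcommand{\Aut}{\mathrm{Aut}}\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\sgn}{\mathrm{sgn}}\newcommand{\diag}{\mathrm{diag}}\newcommand{\Ind}{\mathrm{Ind}}
\newcommand{\Hom}{\mathrm{Hom}}\newcommand{\cL}{\mathcal L}\newcommand{\cS}{\mathcal S}
\newcommand{\cP}{\mathcal P}\newcommand{\sg}{{}^\sigma\!}\renewcommand{\Re}{\mathrm{Re}\,}
\newcommand{\deto}{{\det}_o}\newcommand{\dete}{{\det}_e}\newcommand{\detE}{{\det}_E}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
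\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}\newtheorem{remark}[theorem]{Remark}

\begin{document}
\begin{center}
{\bf\Large Critical $L$-values for cohomological forms on $\GSp_{2n}$\\[1mm] and their Artin twists}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We prove the reciprocity law suggested by Deligne's conjecture for the standard $L$-function of a cohomological cuspidal representation of $\GSp_{2n}$ over a totally real field, twisted by an arbitrary Artin representation. There is no condition on degree, weight or level, and the representation need not be holomorphic. All critical points are covered, except that for non-abelian twists of non-tempered Arthur parameters we omit the points at which a factor of the $L$-function is a central value. As an application we compare the Petersson norms of a Hilbert--Siegel cusp form and of a base change of it. The proof replaces the pullback formula by a cohomological form of the Bump--Friedberg integral, and combines this with potential automorphy.
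\end{abstract}
\tableofcontents

\section{Introduction}
\subsection{Critical $L$-values}
Deligne's conjecture \cite{D79} predicts how $\Aut(\C)$ acts on critical $L$-values once they are divided by a period. It also predicts that the same period serves for all twists by Artin representations. For the standard $L$-function of a Siegel cusp form, statements of this kind have been studied since the work of Harris and Sturm, with holomorphic forms and twists by characters as the setting.

Pitale, Saha and Schmidt \cite[Theorem 1.1]{PSS} proved such a reciprocity law in degree $2$ and arbitrary level. They assumed that the weights $k_1\ge k_2\ge6$ have equal parity and that the critical point satisfies $r\ge4$. The range of degrees, weights and points was enlarged in \cite{PSS2,Liu,HPSS}. Most recently, Horinaga and Kakuhama \cite{HK} treated holomorphic Hilbert--Siegel forms in the left half plane, and at $r=1$ under a ramification hypothesis.

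Here we drop both the holomorphy of the form and the requirement that the twist be a character. Let $F$ be totally real, of degree $d$ and discriminant $D$. We call a cuspidal representation $\pi$ of $\GSp_{2n}(\A_F)$ \emph{cohomological} if at each real place $v$ its infinitesimal character on $\Sp_{2n}$ is given by integers $\ell_{v,1}>\dots>\ell_{v,n}>0$. This allows every discrete series. Holomorphic forms of weight $(k_{v,j})$ have $\ell_{v,j}=k_{v,j}-j$.

Let $\boxplus_i\tau_i[a_i]$ be the Arthur parameter of $\pi|_{\Sp_{2n}}$. For an Artin representation $\rho$ of $F$ it defines the standard $L$-function $L(s,\pi\boxtimes\rho)$, of degree $(2n+1)\dim\rho$. The critical points are listed in Lemma \ref{critical}. Call an integer $r$ \emph{exceptional} if $|r-\frac12|<a_i/2$ for some even $a_i$. If all $a_i=1$, there are no exceptional integers.

\begin{theorem}\label{main}
For each cohomological cuspidal representation $\pi$ of $\GSp_{2n}(\A_F)$ there is a number $C(\pi)\in\C^\times$ with the following properties.
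\begin{enumerate}
\item $C(\pi)$ depends only on the Arthur parameter. In particular it is unchanged under near equivalence and under twisting by characters of the multiplier.
\item Let $\rho$ be any Artin representation of $F$ and $r$ any critical point of $L(s,\pi\boxtimes\rho)$. If $\rho$ is not a sum of characters, assume that $r$ is not exceptional. Put $e=n+1$ if $r\ge1$ and $e=n$ if $r\le0$. Then the $L$-function is finite at $r$, and for every finite set $S$ of places and every $\sigma\in\Aut(\C)$,
\begin{equation}\label{law}
\sigma\left(\frac{L^S(r,\pi\boxtimes\rho)}{G(\det\rho)^e\big(D^{e/2}(2\pi i)^{der}C(\pi)\big)^{\dim\rho}}\right)
=\frac{L^S(r,\sg\pi\boxtimes\sg\rho)}{G(\det\sg\rho)^e\big(D^{e/2}(2\pi i)^{der}C(\sg\pi)\big)^{\dim\rho}}.
\end{equation}
\end{enumerate}
Here $G$ is the Gauss sum, and $L^S$ omits the factors in $S$ and at infinity.
\end{theorem}

\begin{remark}
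The setting of \cite{PSS} is $F=\Q$, $n=2$, $\pi$ holomorphic and $\dim\rho=1$. Our Gauss sum is then $G(\chi)^3$, as in the revised version \cite{PSS2}. For $n=2$ the only exceptional critical points are $r=0,1$ for parameters of Saito--Kurokawa type. So the whole range of \cite{PSS} is covered for every $\rho$.
\end{remark}

\begin{remark}
Two things separate Theorem \ref{main} from the full conjecture. First, we do not identify $C(\pi)$ with the period of a motive. Second, exceptional points are omitted for non-abelian $\rho$. These involve central values such as $L(E\otimes\rho,1)$ for an elliptic curve $E$, which are not known in general even to be finite.
\end{remark}

For holomorphic forms the period is a Petersson norm. We write $A\sim B$ if $\sigma(A/B)=\sg A/\sg B$ for all $\sigma\in\Aut(\C)$, where $\sg A$ and $\sg B$ are formed from the conjugate data.

\begin{corollary}\label{petersson}
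Let $\phi$ be a holomorphic Hilbert--Siegel cusp form in $\pi$ of weight $(k_{v,j})$, $k_{v,n}>n$, with Fourier coefficients in a CM field. Assume that $\min_v k_{v,n}-n$ is not exceptional. Take Petersson norms with the Tamagawa measure.
\begin{enumerate}
\item We have $C(\pi)\sim(2\pi i)^{\sum k_{v,j}}\langle\phi,\phi\rangle$.
\item Let $K/F$ be any finite totally real extension, solvable or not. Let $\phi_K$ be a form of the same kind over $K$ whose weights and standard Satake parameters are the base change of those of $\phi$. Then $\langle\phi_K,\phi_K\rangle\sim\langle\phi,\phi\rangle^{[K:F]}$.
\end{enumerate}
\end{corollary}

\subsection{An integral representation on $\GL_N$}
Brauer induction and potential automorphy express an Artin twist through character twists over larger fields. Following Taylor, this idea has been applied to critical values by Harris \cite{Ha} and, for Hilbert modular forms, by Virdol \cite{Vi}. In our situation the parameter may break into pieces over the larger fields, and these need not come from holomorphic Siegel forms. We therefore need the following statement on $\GL_N$. The notation is explained in Sect.~\ref{regalg}.

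\begin{theorem}\label{GLN}
Let $\Pi$ be a regular algebraic cuspidal representation of $\GL_N(\A_F)$ and let $\varepsilon\in\{\pm1\}^d$. There are numbers $\Omega^\varepsilon(\sg\Pi)\in\C^\times$ such that
\[
\cL(r,\Pi\otimes\chi)\sim\big((2\pi i)^{dr}G(\chi)\big)^e\,\Omega^\varepsilon(\Pi)
\]
for all finite order Hecke characters $\chi$ and critical points $r$ with $(-1)^r\chi_v(-1)=\varepsilon_v$ for all $v\mid\infty$. Here $e=\lfloor N/2\rfloor$ if $r$ is left of the center, and $e=\lceil N/2\rceil$ otherwise.
\end{theorem}

Representations of symplectic type are treated in \cite{JST,JLST}. Mahnkopf \cite{Ma} and Chen \cite{Ch} obtain results of this nature from Rankin--Selberg integrals under conditions on the weight. We use instead the integral of Bump and Friedberg \cite{BF}, which represents the standard $L$-function times the exterior square. It pairs a cuspidal class of lowest degree with an Eisenstein class. We place the exterior square at the edge of its critical strip, where it does not vanish.

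\subsection{The archimedean integral}
Most of the work lies in the archimedean integral. For trivial coefficients we show that it is non-zero by restricting to $\GL_{N-1}(\R)$, comparing with the functional in Sun's theorem \cite{Su}, and testing on an explicit differential form. We pass to general coefficients by translation and an open orbit integral. This second step adapts the method of Li, Liu and Sun \cite{LLS}; compare also \cite{JLST}. Local Bump--Friedberg integrals are the subject of the recent preprint \cite{Loc}, and we claim no priority for Lemma \ref{orbit}.

Theorem \ref{GLN} is proved in Sects.~\ref{eis}--\ref{global}, and Theorem \ref{main} in Sect.~\ref{artin}. Arthur's classification \cite{Ar}, with the complements \cite{AGI,HD}, is used only to pass from $\GSp_{2n}$ to general linear groups.

\section{Preliminaries}
\subsection{Basic notation}
Let $\psi$ be the standard character of $F\bs\A$, equal to $e^{2\pi ix}$ at the real places. For $\sigma\in\Aut(\C)$ define $u_\sigma\in\widehat\Z^\times$ by $\sigma(\psi(x))=\psi(u_\sigma x)$ on $\A_f$. The only property of the Gauss sum that we use is
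\begin{equation}\label{gauss}
\sigma(G(\chi))=\sg\chi(u_\sigma)\,G(\sg\chi).
\end{equation}
Put $m=\lfloor N/2\rfloor$, $p=\lceil N/2\rceil$ and $b=mp$. Put $s_0=\frac12$ for even $N$ and $s_0=1$ for odd $N$. In $\GL_N$, let $U$ be the upper unipotent group, with character $\psi(\sum u_{q,q+1})$. Let $B^-$ be the lower Borel subgroup and $\delta$ the modulus character of the upper one.

Let $H\cong\GL_p\times\GL_m$ be the centralizer of $\Xi=\diag(1,-1,1,\dots)$. Put $U_H=U\cap H$, with modulus character $\delta_H$. Write $\deto$ and $\dete$ for the determinants of the blocks with odd and with even indices. Let $E$ be the $p$-dimensional space of columns supported on the indices $\equiv N\bmod2$. Let $E^*\ni e_N$ be the dual space of rows, and $\detE$ the determinant of $H$ on $E$. A prime denotes the corresponding object for $\GL_{N-1}$. To characters $\chi_1,\chi_2$ we attach the character
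\[
\mu=\chi_1(\deto/\dete)\,\chi_2(\dete)\,|\dete/\deto|^{1-s_0}
\]
of $H$. Note that $\delta^{1/2}\delta_H^{-1}=|\deto/\dete|^{1-s_0}$. The character $x\mapsto x^j$ of $\R^\times$ is written $x^j$. The \emph{exponent} of $a=\sgn^\epsilon|\cdot|^s$ is $s$, and $\Re a$ means $\Re s$.

\subsection{Regular algebraic representations}\label{regalg}
For a dominant $\lambda\in\Z^N$, let $M_\lambda$ be the irreducible representation of $\GL_N$ on the regular functions $P$ with $P(\beta g)=\lambda(\beta)P(g)$ for $\beta\in B^-$.

We recall some facts from \cite{Cl}. A regular algebraic cuspidal $\Pi$ has at each real $v$ the infinitesimal character of some $M_{\lambda_v}$, and $\lambda_{v,i}+\lambda_{v,N+1-i}=w$ is independent of $i$ and $v$. The representation $\Pi_v|\det|^{-w/2}$ is tempered. Moreover $\Pi_v$ is induced from $m$ discrete series of $\GL_2(\R)$ and, for odd $N$, a character $\xi_v$. The cohomology of $\Pi_v\otimes M_{\lambda_v}^\vee$ begins in degree $b$. Each character of $\OO(N)/\mathrm{SO}(N)$ occurs there at most once. The conjugates $\sg\Pi$ are regular algebraic and cuspidal, with the $\lambda_v$ permuted.

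Using the local Langlands correspondence, put
\[
\cL(s,\Pi\otimes\rho)=\prod_{v<\infty}L\big(s-\tfrac{N-1}2,\mathrm{rec}(\Pi_v)\otimes\rho_v\big).
\]
Applying $\sigma$ to the coefficients of an Euler factor gives the Euler factor of $(\sg\Pi,\sg\rho)$; see \cite{He}.

Let $N\ge2$, let $\chi$ have finite order, and put $j=r-p$. We call $(\chi,r)$ \emph{admissible} if for all real $v$
\begin{equation}\label{adm}
\begin{cases}
-\lambda_{v,m}\le j\le-\lambda_{v,m+1}&(N\text{ even}),\\
0\le k\le\lambda_{v,m}-\frac w2\ \text{ and }\ \xi_v\chi_v|\cdot|^{1+j}=x^{k+1},\quad k:=j+\frac w2&(N\text{ odd}).
\end{cases}
\end{equation}
Put $k=0$ for even $N$. The gamma factors show that the admissible pairs are all critical pairs if $N$ is even, and those right of the center if $N$ is odd. For odd $N$ the two sides of the center have opposite signs $\varepsilon$.

At a critical point the functional equation reads
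\begin{equation}\label{FE}
\cL(r,\Pi\otimes\chi)=\epsilon_f\,\gamma_\infty\,\cL(N-r,\Pi^\vee\otimes\chi^{-1}),\qquad\epsilon_f\sim D^{N/2}G(\omega_\Pi\chi^N).
\end{equation}
Here $\omega_\Pi$ is the central character, and the assertion on $\epsilon_f$ follows from \cite[\S5]{D73} and \cite{He}. The explicit gamma factors give $\gamma_\infty\sim c\,(2\pi i)^{Ndr}$, with $c\ne0$ depending only on $\Pi$ and $\varepsilon$. Critical values are finite. The non-central ones are non-zero, by \cite{JS76} and \eqref{FE}.

\subsection{The standard $L$-function}
Let $\pi$ be as in Theorem \ref{main}. Each $\tau_i$ is a self-dual cuspidal representation of some $\GL_{N_i}$. Consider the representations $\tau_i|\det|^c$ with $c=\frac{a_i-1}2,\frac{a_i-3}2,\dots,\frac{1-a_i}2$. Their isobaric sum has trivial central character, and its infinitesimal character is $\{0,\pm\ell_{v,j}\}$. Hence the representations $\tau_i|\det|^{c+(N_i-1)/2}$ are regular algebraic. List them as $\Pi_1,\dots,\Pi_t$ and put
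\begin{equation}\label{product}
L(s,\pi\boxtimes\rho)=\prod_{l=1}^t\cL(s,\Pi_l\otimes\rho).
\end{equation}
At the unramified places this is the usual Euler product. The symbol $\sg\pi$ in \eqref{law} stands for the collection $\{\sg\Pi_l\}$. This is the collection attached to any cuspidal representation with the conjugate Hecke eigenvalues.

\begin{lemma}\label{critical}
Exactly one $N_i$, say $N_0$, is odd. If $a_0>1$ there are no critical points. If $a_0=1$, then $r\ge1$ is critical if and only if, for all real $v$, we have $r\le\ell_{v,n}$ and complex conjugation at $v$ acts in $\rho$ by the scalar $(-1)^{n+r}$. The critical set is stable under $r\mapsto1-r$. We have $a_0=1$ whenever some real component of $\pi$ is a discrete series.
\end{lemma}
\begin{proof}
Each $i$ with $N_i$ odd has $a_i$ odd and contributes $0$ to the infinitesimal character. So there is just one such $i$. If $a_0\ge3$, the archimedean parameter contains three characters $\xi|\cdot|^{-1},\xi,\xi|\cdot|$, which have no common critical point. If $a_0=1$, it consists of $n$ two-dimensional pieces with gamma factors $\Gamma_\C(s+\ell_{v,j})$, and one character. This character is $\sgn^n$ because the determinant is trivial. The description of the critical set follows. Finally, the archimedean packet is an Adams--Johnson packet \cite{AMR}. Its members are cohomologically induced from Levi subgroups with a factor $\Sp_{a_0-1}(\R)$, so they are not discrete series if $a_0>1$.
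\end{proof}

\section{Eisenstein classes and zeta integrals}\label{eis}
In Sects.~\ref{eis}--\ref{real} we assume $N\ge2$.

\subsection{The basic identity}
For $\phi\in\Pi$ and a Schwartz function $\Phi$ on $E^*(\A)$, consider
\begin{equation}\label{BF}
\int_{H(F)\bs H(\A)}\phi(h)\sum_{0\ne\xi\in E^*(F)}\Phi(\xi h)\,\mu(h)\,dh.
\end{equation}
If $\Phi(0)=0=\int\Phi$, this converges for all Hecke characters $\chi_1,\chi_2$ and is holomorphic in them. For factorizable data and large $\Re\chi_1$, $\Re\chi_2$, it unfolds \cite{BF} to the product of the local integrals
\[
Z(W,\Phi,\mu)=\int_{U_H\bs H}W(h)\Phi(e_Nh)\mu(h)\,dh.
\]
Here $W$ is the Whittaker function. For unramified data the local integral equals
\[
L(0,\Pi_v\otimes\chi_{1,v})\,L(0,\Pi_v,\wedge^2\otimes\chi_{2,v}).
\]
General characters cause no change in the proofs. The unfolding consists of Fourier expansions along successive columns, and $\mu$ is trivial on unipotent elements. The unramified calculation is Shintani's formula together with the Schur function identity
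\[
\sum_\kappa s_\kappa(\alpha)X^{\kappa_1-\kappa_2+\kappa_3-\cdots}Y^{\kappa_2+\kappa_4+\cdots}=\prod_i(1-\alpha_iX)^{-1}\prod_{i<l}(1-\alpha_i\alpha_lY)^{-1}.
\]

\subsection{The Eisenstein class}
This class goes back to Nori and Sczech. We follow \cite{BCG} for its construction and \cite{BKL} for its rationality.

For $h\in H(\R)$ with block $h_E$ on $E$, put $Y=h_E\,{}^th_E$. For $\xi\in E^*(\R)$ and $x\in E(\R)$ put $z=x+\frac i2Y\,{}^t\xi$. The form $e^{2\pi i\xi z}dz_1\cdots dz_p$ is closed. Let $\alpha_\xi$ be its restriction to $x=0$, and let $\Theta(Y,x)$ be its integral over $\xi$. Then $\Theta$ is closed, has Gaussian decay in $x$, and has integral $1$ over each fiber $E(\R)$. It is invariant under $H(\R)$ up to $\sgn\detE$. In a left invariant frame we can write
\[
\alpha_\xi=\detE(h)\,\Phi_0(\xi h)
\]
with a vector-valued Schwartz function $\Phi_0$. Over $F$ we take the products of these forms over the real places.

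Let $\varphi$ be a Schwartz function on $E(\A_f)$ with $\varphi(0)=0=\int\varphi$. Put $\Phi_f(\xi)=\int\varphi(y)\psi(-\xi y)\,dy$. All measures at finite places are $\Q$-valued. For a polynomial $Q$ on $E(F_\infty)$ put
\[
\vartheta(Q)=\prod_{v\mid\infty}\sgn\detE(h_v)\sum_{y\in E(F)}\varphi(h_f^{-1}y)\,Q(y)\,\Theta(Y,y-x).
\]
Poisson summation gives, with a constant $c_F\neq0$ depending only on the measures,
\begin{equation}\label{poisson}
\vartheta(Q)|_{x=0}=c_F\,|\detE h|_\A\sum_{\xi\ne0}\Phi_f(\xi h_f)\,Q\big(\tfrac{-\partial_\xi}{2\pi i}\big)\big[\Phi_0(\xi h_\infty)\big].
\end{equation}
Let $S_H$ be the quotient of $H(F)\bs H(\A)$ by a small open compact subgroup, the connected maximal compact subgroup at infinity, and the diagonal $\R_{>0}$. Let $\cP_l$ be the space of polynomials of degree $\le l$. It has the rational structure coming from the $\Q$-vector space $E(F)$.

\begin{lemma}\label{eisrat}
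Integrating \eqref{poisson} along $\R_{>0}$ gives a class $\mathrm{Eis}(\varphi)\in H^{dp-1}(S_H,\cP_l^\vee)$, and $\sigma(\mathrm{Eis}(\varphi))=\mathrm{Eis}(\sigma\circ\varphi)$.
\end{lemma}
\begin{proof}
Work over one component of $S_H$. Let $\Lambda$ be a lattice of periods of $\varphi(h_f^{-1}\cdot)$ that is stable under the fundamental group. Let $\mathcal T$ be the associated bundle with fiber $E(F_\infty)/\Lambda$. The support of $\varphi(h_f^{-1}\cdot)$ defines a torsion multisection $\mathcal D$ disjoint from the zero section. With $\Lambda$ acting by translations, $\cP_l^\vee$ is a local system on $\mathcal T$.

Replace $Y$ by $cY$. As $c\to0$, the form $\vartheta$ decays rapidly off $\mathcal D$ and tends to a delta current on $\mathcal D$. As $c\to\infty$ it decays rapidly everywhere, by Poisson summation and $\Phi_f(0)=0$. So its integral over $c$ is a closed form on $\mathcal T\smallsetminus\mathcal D$. By Stokes' theorem its residue at $y$ is $Q\mapsto\pm\varphi(h_f^{-1}y)Q(y)$. The resulting classes $\zeta_l(\varphi)$ are compatible as $l$ varies.

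The difference $\sigma\zeta_l(\varphi)-\zeta_l(\sigma\circ\varphi)$ has no residue. It therefore comes from $H^{dp-1}(\mathcal T,\cP_l^\vee)$. Now $\cP_l^\vee=\C[\Lambda]/I^{l+1}$, where $I$ is the augmentation ideal. The Koszul complex shows that $H^i(\Lambda,\cP_{l+1}^\vee)\to H^i(\Lambda,\cP_l^\vee)$ is zero for $i<dp$. By the Leray filtration, the map $H^{dp-1}(\mathcal T,\cP_{l+dp}^\vee)\to H^{dp-1}(\mathcal T,\cP_l^\vee)$ is zero. Hence the difference vanishes. Now restrict to the zero section.
\end{proof}

\section{The local integral at finite places}\label{finite}
Let $(\chi,r)$ be admissible. Choose a finite order Hecke character $\theta$ such that
\begin{equation}\label{theta}
\theta_v=\sgn^{N+1+w}\ \ (v\mid\infty),\qquad \omega_\Pi^2\theta^N\text{ and }\omega_\Pi\chi^{p-m}\theta^m\text{ ramify at some finite place}.
\end{equation}
Taking $\theta$ very ramified at an auxiliary place, we see that one $\theta$ serves for any two given $\chi$. If $N$ is even, one $\theta$ serves for all $\chi$. Our global character $\mu$ is defined by
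\[
\chi_1=\chi|\cdot|^{s_0+j},\qquad\chi_2=\theta|\cdot|^{1-w}.
\]
It involves only integral powers of $|\deto|$ and $|\dete|$.

Let $S_0$ be the set of finite places where $\Pi$, $\theta$ or $\psi$ ramifies. Let $S$ be its union with the set of places where $\chi$ ramifies. Put $t_\sigma=\diag(u_\sigma^{1-N},\dots,u_\sigma^{-1},1)$. The formula $\sg W(g)=\sigma(W(t_\sigma g))$ defines a $\sigma$-linear isomorphism between the Whittaker models of $\Pi_f$ and $\sg\Pi_f$. It preserves normalized spherical vectors.

\begin{lemma}\label{bad}
There are $W$ and $\varphi$, standard outside $S$ and with $\varphi(0)=0=\int\varphi$, such that the product $Z_S$ of the local integrals over $S$ is a non-zero finite sum. Let $\sg Z_S$ be formed from $\sg W$, $\sigma\circ\varphi$ and $\sg\mu$. Then
\[
\sigma(Z_S)=c_\sigma\,\sg\chi(u_\sigma)^{-p}\;\sg Z_S,
\]
where $c_\sigma\ne0$ depends only on $\sigma$, $\Pi$ and $\theta$.
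\end{lemma}
\begin{proof}
Let $v\in S$. By the Kirillov model we may take the restriction of $W_v$ to $\GL_{N-1}$ to be supported on $U'K$ and equal to $1$ on $K$, where $K$ is a small principal congruence subgroup. Let $\Phi_v$ be the characteristic function of a much smaller neighborhood of $e_N$. The integrand is then the characteristic function of a compact open subset of $U_H\bs H$.

By \eqref{theta}, at some $v\in S$ there is a central unit $z$ with $\omega_\Pi\mu(z)\ne1$. There we replace $\Phi_v(\xi)$ by $\Phi_v(\xi)-\Phi_v(z\xi)$. This multiplies the integral by $1-\omega_\Pi\mu(z)^{-1}$. Now $\Phi_f(0)=0=\int\Phi_f$, as required.

If $\sigma\circ\varphi$ has transform $\Psi$, then $\sigma(\Phi_f(\xi))=\Psi(u_\sigma\xi)$. Substituting $h\mapsto u_\sigma^{-1}t_\sigma h$ gives
\[
\sigma(Z_S)=\sg\omega_\Pi(u_\sigma)^{-1}\,\sg\mu(u_\sigma^{-1}t_\sigma)\,\sg Z_S.
\]
Finally, $\deto/\dete$ takes the value $u_\sigma^{-p}$ on $u_\sigma^{-1}t_\sigma$.
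\end{proof}

\section{The local integral at a real place}\label{real}
\subsection{Trivial coefficients}
Let $\Pi_0$ be the tempered representation of $\GL_N(\R)$ with $H^b(\mathfrak{gl}_N,\OO(N)\R_{>0};\Pi_0)\ne0$. Take a generating cocycle with values in the Whittaker model. It is a closed $b$-form $\omega_0$ on $\GL_N(\R)/\OO(N)$ which transforms under $U$ by $\psi$.

The symmetric space $X_H$ of $H(\R)$ has dimension $b+p$. Let $\mu_0$ be the character defined by $\chi_1=\sgn^{m+1}|\cdot|^{s_0}$ and $\chi_2=\sgn^{N+1}|\cdot|$. It is the product of $\detE$ and the orientation character of $X_H$. So, multiplying forms by the exterior product, we have up to a positive constant
\[
Z(\omega_0,\Phi_0,\mu_0)=\int_{U_H\bs X_H}\omega_0\wedge\alpha_{e_N}.
\]
The integral converges because $\Pi_0$ is tempered.

\begin{proposition}\label{nonzero}
$Z(\omega_0,\Phi_0,\mu_0)\ne0$.
\end{proposition}
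\begin{proof}
Put $N'=N-1$ and $X'=\GL_{N'}(\R)/\OO(N')$. Write points of $X'$ as $ua$, with $u\in U'$ and $a$ positive diagonal. Put $y_i=a_i/a_{i+1}$, where $a_N=1$, and $t=(\log y_i)\in\R^{N'}$. Consider forms $\beta$ on $X'$ that transform under $U'$ by $\psi$, with the $L^2$-norm over $U'\bs X'$. For such a form of degree $b=\dim X_{H'}$ put
\[
J(\beta)=\int_{U_{H'}\bs X_{H'}}\beta.
\]
Write a point of $X_H$ as $c\,n(x)\,\diag(h',1)$, where $c>0$ and $n(x)\in U_H$ has $x\in\R^{p-1}$ in its last column. Then $\alpha_{e_N}$ is a non-zero multiple of $e^{-\pi c^2}c^{2p-1}dx\,dc$. We must therefore show that $J(\omega')\ne0$, where $\omega'=\omega_0|_{X'}$.

\smallskip\emph{Step 1: estimates.} Let $\Delta$ be the Hodge Laplacian. Let $\cS^q$ consist of the smooth $q$-forms $\beta$ as above for which there is an $\epsilon>0$ with $e^{\epsilon|t|}\Delta^l\beta\in L^2$ for all $l\ge0$. By the elliptic estimate on unit balls of $X'$, this is equivalent to the following: for some $\epsilon>0$, all right derivatives of $\beta$ are $O(\delta'^{1/2}e^{-\epsilon|t|})$. Thus $\cS^\bullet$ is the relative Lie algebra complex of a module. It contains $\omega'$. Indeed, the Whittaker functions of $\Pi_0$ are bounded by $\delta'(a)^{1/2}|\det a|^{1/2}$ times a polynomial in $|t|$, with rapid decay as any $y_i\to\infty$.

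The ratio $\delta'^{1/2}/\delta_{H'}$ is $1$ or $\prod y_{2i-1}^{1/2}$. Multiplication by $2\pi iy_i$, for $i<N'$, is a right derivative on the torus. So the same elliptic estimate and the Cauchy--Schwarz inequality give
\begin{equation}\label{Jbound}
|J(\beta)|\ll\|e^{-f}\|_{L^2(\R^{N'})}\sum_{l\le l_0}\|e^f\Delta^l\beta\|
\end{equation}
for some $l_0$, uniformly over $1$-Lipschitz functions $f(t)$. By Stokes' theorem, $J$ vanishes on $d\cS^{b-1}$.

We also use the identity
\[
\Re\langle\Delta\beta,e^{2f}\beta\rangle=\|(d+d^*)(e^f\beta)\|^2-\|\,|df|e^f\beta\|^2,
\]
applied to bounded truncations of $f$. It gives the Davies--Gaffney estimate
\begin{equation}\label{DG}
\|e^fe^{-T\Delta}\beta\|\le e^{T\sup|df|^2}\|e^f\beta\|.
\end{equation}
In a degree where $\Delta$ has a positive lower bound, and for small $\sup|df|$, it gives the Agmon estimate
\begin{equation}\label{Ag}
\|e^fd^*\Delta^{-1}\beta\|\ll\|e^f\beta\|.
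\end{equation}

\smallskip\emph{Step 2: the spectrum.} By the Whittaker--Plancherel formula \cite[\S2.14]{BP}, $L^2(U'\bs\GL_{N'}(\R),\psi)$ is the direct integral of the tempered representations. Each occurs once, the measure is the Plancherel measure, and the transform is given by Jacquet integrals. By Kuga's lemma $\Delta$ acts through the Casimir operator. On a given representation it vanishes precisely when the cochains are cohomology classes \cite[Ch.~II]{BW}.

Exactly one tempered representation $\Sigma$ has non-zero $(\mathfrak{gl}_{N'},\OO(N'))$-cohomology. This cohomology lies in degrees $b-m,\dots,b$ and is one-dimensional in degree $b$; see \cite[III.5.1]{BW} and \cite[Lemme 3.14]{Cl}. Only finitely many components of the tempered dual support cochains, and the Casimir eigenvalue is a proper function on each. It follows that $\Delta$ has a positive lower bound in degree $b+1$.

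In degree $b$, the spectrum near $0$ comes from the unitary deformations $\Sigma_s$ of $\Sigma$, with $s\in\R^m$ small. Each has a one-dimensional space of cochains, on which $\Delta$ acts by a scalar $\asymp|s|^2$. Let $\eta_s$ be the Jacquet integral of a flat generator, and put $\hat\beta(s)=\langle\beta,\eta_s\rangle$. For $\beta\in\cS^b$ this function is analytic near $0$, by the uniformly tempered estimates of \cite{vdB}.

The number $\hat\omega'(0)=\int\omega'\wedge*\bar\eta_0$ is the Rankin--Selberg pairing at $\frac12$ of lowest degree classes of $\Pi_0$ and $\Sigma$. Their product transforms by the orientation character of $X'$. Sun's theorem \cite{Su} states that the pairing is non-zero on this line. Hence
\begin{equation}\label{sun}
\hat\omega'(0)\ne0.
\end{equation}

\smallskip\emph{Step 3: if $J(\omega')=0$, then $J$ vanishes on every closed $\beta\in\cS^b$.} The infinitesimal character of $\Sigma$ is regular. So every finite jet at $s=0$ is the jet of the eigenvalue on $\Sigma_s$ of some $z$ in the center of the enveloping algebra. By \eqref{sun} we can choose $z$ so that the closed form $\gamma=\beta-z\omega'$ has $\hat\gamma(s)=O(|s|^N)$. By Wigner's lemma \cite[I.4.1]{BW}, $z$ acts on the cohomology of $\cS^\bullet$ by a scalar. Hence $J(\gamma)=J(\beta)$.

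By \eqref{DG}, the form $\gamma-e^{-T\Delta}\gamma=d\int_0^Te^{-T'\Delta}d^*\gamma\,dT'$ is exact in $\cS^\bullet$. So $J(\gamma)=J(e^{-T\Delta}\gamma)$. Step 2 gives $\|\Delta^le^{-T\Delta}\gamma\|\ll T^{-N/2}$. Take $f=|t|/\sqrt T$ with $T$ large. Then \eqref{DG} gives $\|e^{2f}\Delta^le^{-T\Delta}\gamma\|\ll1$. By the Cauchy--Schwarz inequality and \eqref{Jbound},
\[
|J(\gamma)|\ll T^{N'/4}\,T^{-N/4}.
\]
Letting $T\to\infty$ gives $J(\beta)=0$.

\smallskip\emph{Step 4: a closed form on which $J$ is non-zero.} Let $r_l$ be the $l$-th row of $u^{-1}$. For $2i\le N'$ put
\[
\zeta_i=r_{2i-1}-\sqrt{-1}\,y_{2i-1}r_{2i}=(0,\dots,0,1,\zeta_{i,2i},\dots,\zeta_{i,N'}).
\]
The form $d\zeta_{i,2i}\cdots d\zeta_{i,N'}$ is $U'$-invariant. Let $\mathcal I$ be the set of the $m$ indices $l\le N'$ that are not of the form $2i-1$ with $2i\le N'$. Fix $\varrho\in C_c^\infty(\R)$ with integral $1$. For $L>0$ put
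\[
\beta_L=\psi\Big(\sum_{2i<N'}u_{2i,2i+1}\Big)\bigwedge_{l\in\mathcal I}\varrho(t_l+L)\,dt_l\wedge\bigwedge_{2i\le N'}e^{-2\pi\sqrt{-1}\,\zeta_{i,2i}}\,d\zeta_{i,2i}\cdots d\zeta_{i,N'}.
\]
This form has degree $m+\lfloor N'^2/4\rfloor=b$. Evaluating at $u=1$ shows that it is a fixed form, invariant under the upper triangular group, times
\[
\psi(u)\,\delta'(a)^{1/2}\prod_{l\in\mathcal I}\varrho(t_l+L)\prod_{2i\le N'}y_{2i-1}^{(N-2i)/2}e^{-2\pi y_{2i-1}}.
\]
Hence $\beta_L\in\cS^b$. On $X_{H'}$ the row $r_l$ is supported on the indices $\equiv l\bmod2$. So $J(\beta_L)$ is a non-zero constant, independent of $L$, times
\[
\prod_{2i\le N'}\int_0^\infty y^{\lfloor N'/2\rfloor-i}e^{-2\pi y}\,dy\ne0.
\]

All factors of $\beta_L$ except the first are closed. The form $du_{2i,2i+1}$ has length $\asymp y_{2i}\asymp e^{-L}$ on the support of $\beta_L$. In an invariant frame, $\Delta$ acts on the coefficients as a polynomial in the $\partial/\partial t_l$ and the $y_l$. Let $f$ be a small fixed multiple of the distance from the point with coordinates $-L$ on $\mathcal I$ and $0$ elsewhere. Then $\|e^f\Delta^ld\beta_L\|\ll_l e^{-L}$. The form
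\[
\beta_L-d^*\Delta^{-1}d\beta_L
\]
is closed, and it lies in $\cS^b$ by Step 2 and \eqref{Ag}. By \eqref{Jbound}, the value of $J$ on it is $J(\beta_L)+O(e^{-L})$. This is non-zero for large $L$. Step 3 now shows that $J(\omega')\ne0$.
\end{proof}

\subsection{An open orbit integral}
For characters $\nu=(\nu_1,\dots,\nu_N)$ of $\R^\times$, let $I(\nu)$ be the space of smooth functions with $f(\beta g)=\nu\delta^{-1/2}(\beta)f(g)$ for $\beta\in B^-$. The Jacquet integral $W_f(g)=\int_Uf(ug)\bar\psi(u)\,du$ converges when $\Re\nu_i$ is strictly increasing. It is entire on flat sections.

Call the flag of rows $B^-g$ \emph{generic} if it is opposite to $B^-g\Xi$. The two flags then determine $N$ lines, whose order is reversed by $\Xi$. Splitting generators of these lines into odd and even parts shows that $H$ is transitive on generic flags. The stabilizer is the torus acting on the lines by scalars $t_i=t_{N+1-i}$. On it $\deto=t_1\cdots t_p$ and $\dete=t_1\cdots t_m$, and its eigenvalues on $E$ are $t_1,\dots,t_p$. Hence $B^-\times H$ acts simply transitively on a dense open set of pairs $(g,\xi)\in\GL_N\times E^*$. Fix a rational point $(g_0,\xi_0)$ of this set, and put
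\[
\Lambda(f,\Phi,\mu)=\int_{H(\R)}f(g_0h)\Phi(\xi_0h)\mu(h)\,dh.
\]
This is the integral of $f\otimes\Phi$ over $\OO(N)\times E^*$ against a product of complex powers of semi-invariants. The complement of the open orbit is the zero set of a semi-invariant polynomial. So there is an open set of parameters on which the kernel vanishes to any prescribed order along this complement. Moreover $\Lambda$ continues meromorphically to all parameters \cite{At}.

Put $a_{ii}=\nu_i\chi_1$, and $a_{il}=\nu_i\nu_l\chi_2$ for $i<l$. With $\hat\Psi(y)=\int\Psi(x)e^{-2\pi ixy}dx$, define $\Gamma(a)$ by Tate's functional equation $\int\hat\Psi a\,d^\times y=\Gamma(a)\int\Psi a^{-1}dx$. If $a$ has exponent $s$, then
\begin{equation}\label{shift}
\Gamma(ax)=\frac s{2\pi i}\,\Gamma(a).
\end{equation}

\begin{lemma}\label{orbit}
For every $\nu$, and for $\Re\chi_1$ and $\Re\chi_2$ large, we have the identity of meromorphic functions
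\[
Z(W_f,\Phi,\mu)=c(\nu,\chi_1,\chi_2)\prod_{i\le l,\ i+l\le N}\Gamma(a_{il})\cdot\Lambda(f,\Phi,\mu).
\]
Here $c$ is a positive constant times a product of values of $\nu_i,\chi_1,\chi_2$ at fixed non-zero rational numbers.
\end{lemma}
\begin{proof}
Define $K$ on the open orbit by $K(\beta g_0h,\xi_0h)=\nu\delta^{-1/2}(\beta)\mu(h)^{-1}$. We claim that there are birational coordinates $t_{il}$ on $U/U_H$, indexed by $i\le l$ with $i+l\le N$, such that
\begin{equation}\label{chart}
K(u,e_N)\,du=c\prod a_{il}(t_{il})\,d^\times t_{il},\qquad u_{q,q+1}=\sum_{i+l=q+1}t_{il}.
\end{equation}
Write $u=\diag(u',1)n(x)$, with $u'\in U'/U_{H'}$ and last column $x\in E'$. Put $K_1(g',x)=K(\diag(g',1)n(x),e_N)$. For generic $g'$, the stabilizer of its flag splits $x$ into components $x_{il}$ with $i\le l$ and $i+l=N$. An element $t$ of this torus satisfies
\[
K_1(g',tx)=\nu(t)|\det t|^{-1/2}\mu(t)K_1(g',x)=\prod_{i+l=N}a_{il}(t_i)|t_i|^{-1}\cdot K_1(g',x).
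\]
For generic $\xi'\in E'^*$, set $t_{il}=\xi'x_{il}$. Then
\[
K_1(g',x)\,dx=K_2(g',\xi')\prod_{i+l=N}a_{il}(t_{il})\,d^\times t_{il}
\]
for some function $K_2$. On $H'$ we have $\mu\,|{\det}_{E'}|\,|\det|^{-1/2}=\mu'$. So $|\det g'|^{1/2}K_2$ has the same transformation law as $K'$, and is a multiple of it. Evaluation at a rational point shows that the multiple has the stated form. Taking $(g',\xi')=(u',e_{N-1})$ proves \eqref{chart} by induction.

Put $A_q=\prod_{i+l=q+1}a_{il}$ for $q\le N$. Assume first that $\Re\nu_i$ is strictly increasing, that all $\Re a_{il}>0$, and that all $\Re A_q<1$. Put $x(u)=(u_{q,q+1})_q$ and $A(x)=\prod_{q<N}A_q(x_q)$. On the diagonal torus we have $\nu\delta^{1/2}\delta_H^{-1}\mu=\prod_{q\le N}A_q(y_q)$. Here $y_q$ is the $q$-th simple root for $q<N$, and $y_N$ is the last entry. The Iwasawa decomposition and Tate's equation in $N-1$ variables give
\[
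Z=\prod_{q<N}\Gamma(A_q)\cdot Z_1,\qquad Z_1=\int_{H\cap\OO(N)}\int_U\int_{\R^\times}f(u\kappa)A(x(u))^{-1}\Phi(ye_N\kappa)A_N(y)\,d^\times y\,du\,d\kappa.
\]
Here $Z_1$ converges absolutely. To see this, bound $f$ by the positive spherical section. The push-forward of this section under $x(u)$ has all its derivatives in $L^1$, and $A^{-1}$ is uniformly locally integrable.

Now replace $\bar\psi(u)$ in the Jacquet integral by $\Psi(x(u))$, where $\Psi$ is a Schwartz function. The zeta integral becomes absolutely convergent as a multiple integral, and it equals $Z_1\int\Psi A\,d^\times x$. Integrating over $H$ first shows that it also equals
\[
\Lambda\int_{U/U_H}\Psi(x(u))K(u,e_N)\,du=\Lambda\cdot c\,\frac{\prod\Gamma(a_{il})}{\prod_{q<N}\Gamma(A_q)}\int\Psi A\,d^\times x.
\]
The last equality follows from \eqref{chart} and the beta integral. This proves the lemma in the range considered.

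The integral $Z$ is holomorphic wherever $\Re\nu_i$ is strictly increasing and all $\Re A_q>0$. It is also holomorphic wherever $\Re\chi_1$ and $\Re\chi_2$ are large in terms of $\nu$, by the uniform estimates in \cite[\S3]{Ja}. The union of these regions is connected, and the lemma follows.
\end{proof}

\subsection{General coefficients}
Fix a real place $v$ and an admissible pair $(\chi,r)$, and write $\lambda=\lambda_v$. Then
\[
\mu_v=\mu_0\,\sgn(\det)^a\,\eta,\qquad\eta=(\deto/\dete)^j\dete^{-w}.
\]
Here $a\in\{0,1\}$ is given by $\chi_v=\sgn^{m+1+a+j}$, so it depends only on $\varepsilon_v$.

Let $\Delta_i(g)$ be the upper right $i\times i$ minor of $g\Xi g^{-1}$. Let $\Delta_e(g)$ be the minor formed from the first $m$ rows and the even columns of $g$. For even $N$, define $\Delta_o$ in the same way with the odd columns. For odd $N$ and $x\in E$, form the matrix consisting of $x$ and the last $m$ columns of $g^{-1}$, and let $\Delta_*(g,x)$ be the determinant of its odd rows. Put
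\[
P_{\lambda,j}=\prod_{i<m}\Delta_i^{\lambda_i-\lambda_{i+1}}\cdot
\begin{cases}
\det^{\lambda_{m+1}}\Delta_o^{-j-\lambda_{m+1}}\Delta_e^{\lambda_m+j}&(N\text{ even}),\\
\det^{w/2}\Delta_m^{\lambda_m-w/2-k}(\Delta_e\Delta_*)^k&(N\text{ odd}).
\end{cases}
\]
By \eqref{adm} this is a regular function. It has rational coefficients, is homogeneous of degree $k$ in $x$, and satisfies
\begin{equation}\label{cov}
P_{\lambda,j}(\beta gh,h^{-1}x)=\lambda(\beta)\eta(h)^{-1}P_{\lambda,j}(g,x)\qquad(\beta\in B^-,\ h\in H).
\end{equation}
Write $P_{\lambda,j}=\sum_qP_q\otimes Q_q$ with $P_q\in M_\lambda$, and put $D_q=Q_q(-\partial_\xi/2\pi i)$.

\begin{proposition}\label{arch}
There is a $b$-cocycle $\omega_v$ with values in $\Hom(M_\lambda,\Pi_v)$, depending only on $\Pi_v$ and $\varepsilon_v$, on which $\OO(N)$ acts by $\det^a$, such that
\[
\sum_qZ(\omega_v(P_q),D_q\Phi_0,\mu_v)=c(\lambda)\,R(\lambda,j)\,(2\pi i)^{-pj}.
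\]
The left side is defined by meromorphic continuation in $\chi_1,\chi_2$. The numbers $c(\lambda)\in\C^\times$ and $R(\lambda,j)\in\Q^\times$ depend only on the data shown.
\end{proposition}
\begin{proof}
First let $\nu,\chi_1,\chi_2$ be arbitrary. If $f\in I(\nu)$, then $P_qf\in I(\nu\lambda)$. We claim that
\begin{equation}\label{Lshift}
\sum_q\Lambda(P_qf,D_q\Phi,\mu\eta)=R_0\,(2\pi i)^{-k}(s_{pp})_k\,\Lambda(f,\Phi,\mu),\qquad R_0\in\Q^\times.
\end{equation}
Here $s_{il}$ is the exponent of $a_{il}$, and $(s)_k=s(s+1)\cdots(s+k-1)$.

For even $N$ this is immediate from \eqref{cov}. For odd $N$, $P_{\lambda,j}(g_0,x)$ is a non-zero rational multiple of the $k$-th power of the coordinate on which the stabilizer acts by $t_p$. Integrate first over this one-parameter subgroup. The claim then becomes
\[
\int t^k\Psi^{(k)}(t)a_{pp}(t)\,d^\times t=(-1)^k(s_{pp})_k\int\Psi(t)a_{pp}(t)\,d^\times t.
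\]
This calculation is valid where the kernel of $\Lambda$ vanishes to high order on the boundary. So \eqref{Lshift} holds everywhere by continuation.

Passing from $(\nu,\mu)$ to $(\nu\lambda,\mu\eta)$ multiplies $a_{il}$ by $x^{n_{il}}$, where $n_{ii}=\lambda_i+j$ and $n_{il}=\lambda_i+\lambda_l-w$ for $i<l$. These integers are $\ge0$ when $i+l\le N$. When $i+l=N+1$ they vanish, except that $n_{pp}=k$ for odd $N$. The constant in Lemma \ref{orbit} changes by a rational factor. So Lemma \ref{orbit}, \eqref{shift} and \eqref{Lshift} give
\begin{equation}\label{Zshift}
\sum_qZ(W_{P_qf},D_q\Phi,\mu\eta)=R_1\prod_{i\le l,\ i+l\le N+1}\frac{(s_{il})_{n_{il}}}{(2\pi i)^{n_{il}}}\cdot Z(W_f,\Phi,\mu),
\end{equation}
where $R_1\in\Q^\times$ depends only on $\lambda$ and $j$.

Now let $\nu_i$ have exponent $\frac{N+1}2-i$, with $\nu_i\nu_{N+1-i}=\sgn^N$ for $i\le m$. If $N$ is odd, let $\nu_p=\sgn^{m+a}$. The generic constituent of $I(\nu)$ is then $\Pi_0\otimes\sgn^a$. That of $I(\nu\lambda)$ is $\Pi_v$; for odd $N$ this uses the parity condition in \eqref{adm}. Both principal series are duals of standard modules, on which the Whittaker map is injective \cite[\S2]{Ja}. Hence in each of them the generic constituent is the unique irreducible quotient, and $f\mapsto W_f$ is the quotient map.

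Consider the equivariant map
\[
I(\nu)\to\Hom(M_\lambda,\Pi_v),\qquad f\mapsto(P\mapsto W_{Pf}).
\]
Its image lies in the summand with the infinitesimal character of the trivial representation. This summand is irreducible by the translation principle. So the map factors through $\Pi_0\otimes\sgn^a$. Let $\omega_v$ be the image of $\omega_0\,\sgn(\det)^a$.

Apply \eqref{Zshift} and continue to $\mu=\mu_0\,\sgn(\det)^a$. There $s_{ii}=p+1-i$, and $s_{il}=N+2-i-l$ for $i<l$. These are positive integers throughout the product. Also $\sum n_{il}-pj$ depends only on $\lambda$. The result now follows from Proposition \ref{nonzero}.
\end{proof}

\section{The global integral representation}\label{global}
\subsection{The cohomological pairing}
Let $N\ge2$ and fix $\varepsilon$. The cocycles $\omega_v$ and a finite Whittaker vector $W$ define a rapidly decreasing closed form of degree $db$, with coefficients in $\bigotimes_vM_{\lambda_v}^\vee$. By \cite{Bo} it defines a compactly supported class $[W]$, which can be paired with closed forms of moderate growth by integration.

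The generalized Hecke eigenspace of $\Pi$ in ordinary cohomology is cuspidal, by \cite{Fr} and strong multiplicity one \cite{JS81}. By duality the same holds with compact supports. In degree $db$, each character of the group of components at infinity carries at most one copy of $\Pi_f$. Therefore Schur's lemma gives a constant $\kappa_\sigma\ne0$ with
\begin{equation}\label{schur}
\sigma[W]=\kappa_\sigma[\sg W]\qquad\text{for all }W.
\end{equation}

\begin{proposition}\label{projective}
Fix $\Pi$, $\varepsilon$, $\theta$ and $\sigma$. There is a constant $\kappa\ne0$ such that
\begin{equation}\label{proj}
\sigma\left(\frac{\cL^S(r,\Pi\otimes\chi)}{((2\pi i)^{dr}G(\chi))^p}\right)=\kappa\,\frac{\cL^S(r,\sg\Pi\otimes\sg\chi)}{((2\pi i)^{dr}G(\sg\chi))^p}
\end{equation}
for all admissible $(\chi,r)$ of sign $\varepsilon$ that satisfy \eqref{theta}. Here $S$ is as in Sect.~\ref{finite}.
\end{proposition}
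\begin{proof}
Take $W$ and $\varphi$ from Lemma \ref{bad}. Pull $[W]$ back to $S_H$, which maps properly to the locally symmetric space of $\GL_N$. Multiply by $\mathrm{Eis}(\varphi)$ and contract the coefficients with $\bigotimes_vP_{\lambda_v,j}$. By \eqref{cov}, the result has values in a local system of rank one. This local system is trivialized by the locally constant function
\[
\mu(h)\,|\detE h|_\A^{-1}\prod_{v\mid\infty}\eta(h_v)^{-1}.
\]
We obtain a compactly supported class of degree $db+dp-1=\dim S_H$. Let $\mathcal J$ be its integral, multiplied by the volume of the level subgroup.

Conjugation by $\sigma$ permutes the polynomials $P_{\lambda_v,j}$, and it carries the trivialization for $\mu$ to the one for $\sg\mu$. So Lemma \ref{eisrat} and \eqref{schur} give $\sigma(\mathcal J)=\kappa_\sigma\,\sg\mathcal J$.

On the other hand, \eqref{poisson} and \eqref{cov} express $\mathcal J$ as a finite sum of integrals \eqref{BF}. By Proposition \ref{arch} and analytic continuation,
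\[
\mathcal J=c(\Pi)\prod_{v\mid\infty}R(\lambda_v,j)\cdot(2\pi i)^{-dpr}\,Z_S\;\cL^S(r,\Pi\otimes\chi)\;L^S(1-w,\Pi,\wedge^2\otimes\theta).
\]
The constant $c(\Pi)\ne0$ is independent of $(\chi,r)$. The rational factor is the same for $\Pi$ and $\sg\Pi$.

The last $L$-value lies on the edge of the critical strip. By Shahidi \cite{Sh}, neither the twisted exterior square nor the twisted symmetric square $L$-function vanishes there. Their product is a Rankin--Selberg $L$-function, which has no pole because $\omega_\Pi^2\theta^N$ is ramified. So the last $L$-value is finite and non-zero. The same is true with $S_0$ in place of $S$. The quotient of these two values is a finite product of unramified Euler factors, which is equivariant under $\sigma$. Since $S_0$ is independent of $\chi$, the proposition follows from Lemma \ref{bad} and \eqref{gauss}.
\end{proof}

\subsection{Proof of Theorem \ref{GLN}}
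For $N=1$ the theorem is Siegel's rationality theorem \cite{Si} together with \eqref{FE}. Let $N\ge2$, and put
\[
\cL^*(\Pi,\chi,r)=\cL(r,\Pi\otimes\chi)\big/\big((2\pi i)^{dr}G(\chi)\big)^e.
\]
We claim that for each $\sigma$ there is a $\kappa\ne0$ such that
\begin{equation}\label{star}
\sigma(\cL^*(\Pi,\chi,r))=\kappa\,\cL^*(\sg\Pi,\sg\chi,r)\qquad\text{for all critical pairs of sign }\varepsilon.
\end{equation}
At or right of the center the local Euler factors have no poles \cite{JS81}. So we may restore them in \eqref{proj}. Any two pairs admit a common $\theta$, so one constant $\kappa$ serves for all these pairs.

Applying this to $\Pi^\vee$ and using \eqref{FE}, we get \eqref{star} left of the center, possibly with another constant. For odd $N$ the two sides have different signs, and the claim follows. For even $N$, fix $\theta$ and a critical $r$ left of the center. Choose $\chi$ of the right signature and so ramified on $S_0$ that all Euler factors in $S$ equal $1$. Then $\cL^S(r,\Pi\otimes\chi)=\cL(r,\Pi\otimes\chi)\ne0$. Since $(\chi,r)$ is admissible, \eqref{proj} shows that the two constants agree.

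If all the values in \eqref{star} vanish, take $\Omega^\varepsilon=1$. Otherwise choose $(\chi_0,r_0)$ with a non-zero value. For each conjugate $\Pi'$ of $\Pi$ put
\[
\Omega^\varepsilon(\Pi')=\sum_{\gamma\in\Gal(\Q(\chi_0)/\Q)}\gamma(y)\,\cL^*(\Pi',{}^\gamma\!\chi_0,r_0).
\]
By linear independence of characters we can choose $y\in\Q(\chi_0)$ so that $\Omega^\varepsilon(\Pi)\ne0$. Then \eqref{star} gives $\sigma(\Omega^\varepsilon(\Pi))=\kappa\,\Omega^\varepsilon(\sg\Pi)$. Dividing \eqref{star} by this identity proves the theorem.\qed

\section{Artin twists and critical $L$-values}\label{artin}
\subsection{Potential automorphy}
Let $\Pi$ be regular algebraic, cuspidal and essentially self-dual. For each $\iota:\overline\Q_\ell\cong\C$ there is a semisimple representation $V_\iota(\Pi)$ of the absolute Galois group $G_F$. It is pure and polarized, and has distinct Hodge--Tate weights, which are given by the infinitesimal character. It matches $\Pi|\det|^{(1-N)/2}$ at all finite places not above $\ell$. See \cite[Theorem 2.1.1]{BLGGT} and \cite{Ca}. We call a Galois representation \emph{automorphic} if it has this form. We need two results.

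\begin{itemize}
\item[(A)] (Patrikis--Taylor \cite[Theorem 2.1 and its proof]{PT}.) Let $L/F$ be finite, Galois and totally real. There are a finite totally real Galois extension $F'/F$ containing $L$, and an $\iota$, with the following property. Every irreducible constituent of $V_\iota(\Pi)|_{G_{F'}}$ is polarized by the given pairing and is automorphic.
\item[(B)] (Solvable descent \cite[Lemma 2.2.2]{BLGGT}.) Let $F'/K$ be a solvable Galois extension of totally real fields. A polarized representation of $G_K$ whose restriction to $G_{F'}$ is irreducible and automorphic is itself automorphic.
\end{itemize}

\begin{proposition}\label{twist}
Let $\Pi$ be as above, and let $\rho$ factor through a finite totally real Galois extension $L/F$. Then $\cL(s,\Pi\otimes\rho)$ is meromorphic. At each non-central critical point $r$ of $\cL(s,\Pi)$ it is finite and non-zero, and
\[
\cL(r,\Pi\otimes\rho)\sim G(\det\rho)^e\,\cL(r,\Pi)^{\dim\rho},
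\]
with $e$ as in Theorem \ref{GLN}.
\end{proposition}
\begin{proof}
Take $F'$ and $\iota$ from (A), and put $V=V_\iota(\Pi)$. Let $K$ be an intermediate field with $F'/K$ solvable. The Hodge--Tate weights are distinct, so $V|_{G_{F'}}$ is multiplicity free. Hence $G_K$ permutes its irreducible subspaces. Choose one subspace in each orbit, and let $G_{K_l}$ be its stabilizer. By (B) we obtain cuspidal representations $\Sigma_l$ over $K_l$ with
\begin{equation}\label{clifford}
V|_{G_K}\cong\bigoplus_l\Ind_{K_l}^KV_\iota(\Sigma_l).
\end{equation}
By Chebotarev's theorem this holds for every $\iota$. So it gives an identity of Euler factors at all finite places, also after twisting.

Next we compare archimedean parameters. All real places of $K$ split in $K_l$. By \eqref{clifford}, the Hodge--Tate weights of $\Pi$ at a place of $K$ are the union of those of the $\Sigma_l$ at the places above it. A $\Sigma_l$ of odd rank has the middle weight at every place. So there is no such $\Sigma_l$ if $N$ is even. If $N$ is odd there is exactly one, and it has $K_l=K$. The two-dimensional pieces of the archimedean parameters are determined by the weights. The remaining character is determined by the determinant of \eqref{clifford}. Hence $r$ is critical and non-central for every $\Sigma_l$, and the exponents $e_l$ in Theorem \ref{GLN} satisfy $\sum_l[K_l:K]e_l=e$.

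Let $\chi$ be a character of $\Gal(F'/K)$. It is totally even. Apply Theorem \ref{GLN} over $K_l$, once with $\chi\circ N_{K_l/K}$ and once with the trivial character. Both values are non-zero, and the period cancels in their quotient. With \eqref{gauss} we get
\begin{equation}\label{quot}
\frac{\cL(r,\Pi\otimes\Ind_K^F\chi)}{\cL(r,\Pi\otimes\Ind_K^F1)}=\prod_l\frac{\cL(r,\Sigma_l\otimes\chi\circ N_{K_l/K})}{\cL(r,\Sigma_l)}\sim G(\chi)^e.
\end{equation}
The factorization also holds for the conjugate data, because it is an identity of Euler factors.

Brauer's theorem in degree zero gives integers $n_i$ with
\[
\rho-(\dim\rho)\cdot1=\sum_in_i\,\Ind_{K_i}^F(\chi_i-1),\qquad F'/K_i\text{ solvable}.
\]
To obtain this, multiply the left side by Brauer's expression for $1$, and apply \cite[Proposition 1.5]{D73} to each elementary subgroup. So $\cL(s,\Pi\otimes\rho)/\cL(s,\Pi)^{\dim\rho}$ is a product of integral powers of quotients as in \eqref{quot}. Finally, $\det\Ind_{K_i}^F(\chi_i-1)$ is the restriction of $\chi_i$ to $\A_F^\times$. Hence $\prod_i\chi_i(u_\sigma)^{n_i}=\det\rho(u_\sigma)$, and \eqref{gauss} gives $\prod_iG(\chi_i)^{n_i}\sim G(\det\rho)$.
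\end{proof}

\subsection{Proof of Theorem \ref{main}}
By Lemma \ref{critical} we may assume that $a_0=1$. Once the $L$-value is known to be finite, removing Euler factors multiplies it by an equivariant quantity. So we may take $S$ to be empty.

Let $\rho=\chi$ be a character and let $r\ge1$ be critical. By Lemma \ref{critical}, $\varepsilon_v=(-1)^n$ for all $v$. Exactly one factor of \eqref{product} has odd rank, and $r$ lies right of its center. So the exponents in Theorem \ref{GLN} add up to $n+1$, and \eqref{law} holds with
\[
C(\pi)=D^{-(n+1)/2}\prod_{l=1}^t\Omega^\varepsilon(\Pi_l).
\]
This number depends only on the parameter.

In the functional equation $L(r,\pi\boxtimes\chi)=\epsilon_f\gamma_\infty L(1-r,\pi\boxtimes\chi^{-1})$ we have $\epsilon_f\sim D^{1/2}G(\chi)^{2n+1}$. The gamma factors in the proof of Lemma \ref{critical} give $\gamma_\infty\sim(2\pi i)^{d((2n+1)r-n)}$. Hence \eqref{law} holds at $1-r$, with $e=n$ and the same $C(\pi)$. By multiplicativity it holds for all sums of characters.

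Now let $\rho$ be arbitrary, and let $r$ be critical and not exceptional. By Lemma \ref{critical}, all complex conjugations act in $\rho$ by the same scalar. Choose a character $\chi_0$ with $\chi_0^2=1$ and with this sign at every real place. Then $\rho\otimes\chi_0$ factors through a totally real field. Since $r$ is not exceptional, it is non-central for each factor of \eqref{product}. Applying Proposition \ref{twist} to each $\Pi_l\otimes\chi_0$ gives
\[
L(r,\pi\boxtimes\rho)\sim G(\det(\rho\otimes\chi_0))^e\,L(r,\pi\boxtimes\chi_0)^{\dim\rho}.
\]
Together with the case of $\chi_0$ and \eqref{gauss}, this proves \eqref{law}.\qed

\subsection{Proof of Corollary \ref{petersson}}
Let $\chi\ne1$, let $r\le0$ be critical, and let $S$ contain the ramified places. Horinaga and Kakuhama \cite[Theorem 1.1]{HK} prove that
\begin{equation}\label{HK}
L^S(r,\pi\boxtimes\chi)\sim D^{n/2}G(\chi)^n(2\pi i)^{\sum k_{v,j}+dnr}\langle\phi,\phi\rangle.
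\end{equation}
Take $r=1+n-\min_vk_{v,n}$, which is not exceptional. Take $\chi$ of the right signature and so ramified on $S$ that the Euler factors there equal $1$. Then the value in \eqref{HK} is non-zero. Comparison with \eqref{law} proves the first part.

For the second part, enlarge $S$ to contain the places that ramify in $K$ or for $\phi_K$. Put $\rho=\chi\otimes\Ind_K^F1$, and choose $\chi$ so ramified that the Euler factors of $L(s,\pi\boxtimes\rho)$ in $S$ equal $1$. Then $L^S(r,\pi\boxtimes\rho)\ne0$ by Proposition \ref{twist}. This number is the value of the $L$-function of $\phi_K$ twisted by $\chi\circ N_{K/F}$. Evaluate it by \eqref{HK} over $K$, and also by \eqref{law} and the first part. By \eqref{gauss},
\[
G(\det\rho)\sim G(\chi\circ N_{K/F})\,(D_K/D^{[K:F]})^{1/2}.
\]
So the Gauss sums, the discriminants and the powers of $2\pi i$ cancel. What remains is $\langle\phi_K,\phi_K\rangle\sim\langle\phi,\phi\rangle^{[K:F]}$.\qed

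\end{document}
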